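\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{main-theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\dd{\mathrm d}
\def\i{\mathrm i}
\def\f{\mathbf f}
\def\P{\mathbf P}
\def\G{\mathcal G}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title[Square-integrable first-order terms]{Inverse boundary value problems with square-integrable first-order terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove uniqueness in three inverse boundary value problems with first-order coefficients below the scale-invariant integrability. In dimension three, boundary measurements for the steady convection equation determine every incompressible velocity field of finite energy. In every dimension $n\ge3$, the Cauchy data of a magnetic Schr\"odinger operator determine the magnetic field of an arbitrary real potential in $L^2$, and the exponent $2$ is optimal. For the time-dependent convection equation, lateral measurements determine incompressible fields in $L^{(n+2)/2}$, and hence every three-dimensional Leray--Hopf flow. No smallness is assumed. The proofs treat a whole family of rotated exponentials at once, and show that the singularities of the coefficients obstruct only a small proportion of its dimensions.
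\end{abstract}

\maketitle

\section{Introduction}

In this paper we recover first-order terms that are too singular to be treated as perturbations of the Laplacian. To see the difficulty, consider the equation $-\Delta u+b\cdot\nabla u=0$ in dimension $n\ge3$. The usual way to determine $b$ from boundary data is to construct complex geometrical optics solutions
\[
u=e^{\tau(e_1+\i\theta)\cdot x}(a+r),\qquad |\theta|=1,\quad\theta\perp e_1,\quad\tau\to\infty .
\]
The amplitude $a$ solves a transport equation that regularizes only along the planes spanned by $e_1$ and $\theta$. Caro, Mero\~no and Parissis \cite{CMP} quantified the regularity that is regained by averaging over rotations. Their stated motivation was this inverse problem and its time-dependent version, for bounded $b$.

For fields outside the scale-invariant space $L^n$ there is a more serious obstacle. However large $\tau$ is, there may be regions where $b\cdot\nabla$ dominates the Laplacian at the scale $1/\tau$, and there the equation for $r$ cannot be solved by iteration. But if $b\in L^2$, only $o(\tau^{n-2})$ cubes of side $1/\tau$ carry a field of mean square larger than $\tau^2$. On the other hand, rotating $\theta$ about $e_1$ produces about $\tau^{n-2}$ almost orthogonal exponentials. We show that the singularities can be neutralized by a number of linear conditions that is small compared with $\tau^{n-2}$, and that enough solutions survive to solve the inverse problem.

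\subsection{Main results}
Let $\Omega\subset\R^n$ be a bounded Lipschitz domain. For $A,b\in L^2(\Omega;\R^n)$ and $q\in L^1(\Omega;\C)$, write $\nabla_A=\nabla+\i A$ and
\begin{equation}\label{id:L}
L=-\nabla_A\cdot\nabla_A+b\cdot\nabla_A+q .
\end{equation}
To each $u\in H^1(\Omega)\cap L^\infty(\Omega)$ we associate the distribution
\[
\langle\mathcal Nu,\varphi\rangle=\int_\Omega\nabla_Au\cdot\nabla_{-A}\varphi+(b\cdot\nabla_Au+qu)\varphi,\qquad\varphi\in C_c^\infty(\R^n).
\]
We call $u$ a solution of $Lu=0$ if $\mathcal Nu$ vanishes in $\Omega$. In that case $\mathcal Nu$ is its Neumann datum. The Cauchy data set $\mathscr C_{A,b,q}$ consists of the pairs $(u|_{\partial\Omega},\mathcal Nu)$ given by all solutions. When $A=0$, $q=0$ and $\dv b=0$, it is the graph of the Dirichlet-to-Neumann map on $H^{1/2}(\partial\Omega)\cap L^\infty(\partial\Omega)$.

\begin{main-theorem}\label{th:steady}
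Let $n\ge3$ and $p>n/2$, and assume that $\R^n\setminus\overline\Omega$ is connected. Let $b_1,b_2\in L^2\cap L^p(\Omega;\R^n)$ be divergence free. If $\mathscr C_{0,b_1,0}=\mathscr C_{0,b_2,0}$, then $b_1=b_2$.
\end{main-theorem}

For $n=3$ the only hypothesis on the size of the flows is that their kinetic energy be finite. This is also the condition that makes $b\cdot\nabla u$ integrable for $u\in H^1$. In the magnetic problem we reach $L^2$ in every dimension. We write $q_-=\max(-\re q,0)$.

\begin{main-theorem}\label{th:magnetic}
Let $n\ge3$ and $p>n/2$. For $j=1,2$, let $A_j\in L^2(\Omega;\R^n)$ and $q_j\in L^1(\Omega;\C)$, with $(q_j)_-\in L^p(\Omega)$. If $\mathscr C_{A_1,0,q_1}=\mathscr C_{A_2,0,q_2}$, then $\dd A_1=\dd A_2$. If moreover $q_1-q_2\in L^s(\Omega)$ for some $s>1$, then $q_1=q_2$.
\end{main-theorem}

Now let $b$ depend on $t\in(0,T)$. For bounded $u\in L^2(0,T;H^1(\Omega))$, set
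\[
\langle\mathcal Nu,\varphi\rangle=\int_0^T\!\!\int_\Omega-u\,\partial_t\varphi+\nabla u\cdot\nabla\varphi+(b\cdot\nabla u)\varphi,\qquad\varphi\in C_c^\infty([0,T)\times\R^n).
\]
This functional vanishes on $C_c^\infty([0,T)\times\Omega)$ precisely when $u$ solves $\partial_tu-\Delta u+b\cdot\nabla u=0$ with zero initial value. The lateral Cauchy data are the pairs $(u|_{(0,T)\times\partial\Omega},\mathcal Nu)$ given by these solutions.

\begin{main-theorem}\label{th:time}
Let $n\ge2$, and let $b_1,b_2\in L^{(n+2)/2}((0,T)\times\Omega;\R^n)$ be divergence free and tangent to $\partial\Omega$, in the sense that their extensions by zero are divergence free. If their lateral Cauchy data coincide, then $b_1=b_2$.
\end{main-theorem}

The scale-invariant exponent in this problem is $n+2$. A Leray--Hopf solution of the three-dimensional Navier--Stokes equations with no-slip condition belongs to $L^{10/3}$ in space-time. It is therefore determined by boundary measurements of a passive scalar, whether or not it develops singularities. For $n=2$ the theorem covers all square-integrable flows tangent to the boundary.

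The next result shows that $L^2$ cannot be enlarged within the Lebesgue scale in Theorem \ref{th:magnetic}, and that incompressibility cannot be dropped from Theorem \ref{th:steady} in dimension three.

\begin{main-theorem}\label{th:counter}
Let $n\ge3$.
\begin{enumerate}
\item[(a)] There is a real $A$, compactly supported in $\Omega$ and belonging to $L^r$ for all $r<2$, such that $\dd A\ne0$ and $\mathscr C_{A,0,0}=\mathscr C_{0,0,0}$.
\item[(b)] There are distinct $b_1,b_2\in L^2(\Omega;\R^n)$, compactly supported in $\Omega$, such that $\mathscr C_{0,b_1,0}=\mathscr C_{0,b_2,0}$.
\end{enumerate}
\end{main-theorem}

In (a), the solutions and the conjugates of the test functions are the bounded functions $y$ with $\nabla_Ay\in L^2$. For $A\in L^2$ this class is $H^1\cap L^\infty$.

We do not claim that the exponents $n/2$ and $(n+2)/2$ are optimal. We also do not treat the endpoint $s=1$ in Theorem \ref{th:magnetic}, or steady compressible fields, even bounded ones.

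\subsection{Rough first-order terms and inverse problems}
Following Sylvester and Uhlmann \cite{SU}, uniqueness for magnetic operators was proved by Sun \cite{Sun} for small fields and by Nakamura, Sun and Uhlmann \cite{NSU} for smooth ones. Krupchyk and Uhlmann \cite{KU1} reached bounded potentials. Haberman \cite{H} treated, for $n=3$, potentials that are small in $W^{\epsilon,3}$ for some $\epsilon>0$. For steady convection, uniqueness is known for smooth fields \cite{CNS}, Lipschitz fields \cite{Salo}, H\"older fields of exponent above $2/3$ \cite{Po}, and fields in $H^1\cap L^\infty$ \cite{KU2}. Those results do not require incompressibility. Bounded time-dependent fields were studied by Caro and Kian \cite{CK}. In all these works the first-order term is subcritical.

The closest works in method are those of Chen, Jiang, Liu and Tao on the conductivity equation. They prove uniqueness for $W^{1,n}$ conductivities in \cite{CJLT1} and, among other results, for uniformly elliptic $W^{1,2}$ conductivities in \cite{CJLT2}. The idea of correcting superpositions of exponentials after imposing $o(\tau^{n-2})$ linear conditions on their coefficients is theirs. In their setting the drift is a gradient, which the Liouville transformation removes, and the leading terms are harmonic.

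A field with nonzero curl cannot be removed. It changes the amplitude at order one, through an exponential which is unbounded for $L^2$ fields. We deal with this by combining weak Schatten-type counts with a convexified weight, in such a way that the estimates are uniform along smooth approximations of the field. At scales below $1/\tau$ we use incompressibility and the diamagnetic inequality.

We also borrow the periodic Faddeev operator of H\"ahner \cite{Hah}, norms modelled on those of Haberman and Tataru \cite{HT}, and the use of convexification to remove smallness \cite{KU1,CR}. The counting argument is Rumin's \cite{R}, as used by Frank \cite{F2}. Its role in Theorem \ref{th:time} resembles that of Lieb--Thirring inequalities in the count of unstable directions of a fluid \cite{Li}. Local boundedness for supercritical incompressible drifts is studied in \cite{AD}.

\subsection{Outline}
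Section \ref{sec:precise} reduces Theorems \ref{th:steady} and \ref{th:magnetic} to one statement. Section \ref{sec:time} contains the counting lemma and the proof of Theorem \ref{th:time}, which is short and serves as a model for the steady case. The estimates for the steady case are in Section \ref{sec:estimates}, and they are applied in Section \ref{sec:cgo}. Theorem \ref{th:counter} is proved in Section \ref{sec:counter}.

\section{A more precise statement in the steady case}\label{sec:precise}

Let $B_R$ be the ball of radius $R$ centred at the origin. Fix $n\ge3$ and $p>n/2$. We call a triple $(A,b,q)$ \emph{admissible} if it is compactly supported in $B_1$, the fields $A$ and $b$ are real, and
\[
A\in L^2,\qquad b\in L^2\cap L^p,\qquad\dv b=0\text{ in }\R^n,\qquad q\in L^1,\qquad q_-\in L^p .
\]
Solutions in open sets are taken in $H^1_{\rm loc}\cap L^\infty_{\rm loc}$. By mollification, they may be tested against any compactly supported function in $H^1\cap L^\infty$.

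\begin{theorem}\label{th:precise}
Let $L_1,L_2$ be the operators \eqref{id:L} of two admissible triples. Assume that for each solution $u_1$ of $L_1u_1=0$ in $B_2$ there is a solution $u_2$ of $L_2u_2=0$ in $B_2$ which equals $u_1$ outside $B_1$. Then $b_1=b_2$ and $\dd A_1=\dd A_2$. If $q_1-q_2\in L^s$ for some $s>1$, then also $q_1=q_2$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{th:steady} and \ref{th:magnetic}]
After a dilation, $\overline\Omega\subset B_{1/2}$. It suffices to extend the coefficients to admissible triples that agree outside $\Omega$. Indeed, given $u_1$, we obtain $u_2$ by replacing $u_1|_\Omega$ with a solution for $L_2$ that has the same Cauchy data. In Theorem \ref{th:magnetic} we extend by zero.

In Theorem \ref{th:steady}, every $f\in C^\infty(\R^n)$ is the trace of a solution $u$. To see this, truncate $b_1$ and solve the Dirichlet problem. The maximum principle bounds the solutions in $L^\infty$, testing with $u-f$ bounds them in $H^1$, and we can pass to the limit. If $\varphi=1$ near $\overline\Omega$, then
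\[
\langle\mathcal Nu,\varphi\rangle=\int_\Omega b_1\cdot\nabla u=\int_\Omega b_1\cdot\nabla f .
\]
Hence the functional $f\mapsto\int_\Omega b_j\cdot\nabla f$ is independent of $j$. It depends only on the trace of $f$ and vanishes on constants. Let $r=\max(2,p)$ and $D=B_{3/4}\setminus\overline\Omega$, which is a connected Lipschitz set. By the extension theorem and Poincar\'e's inequality, the functional is bounded by $C\|\nabla f\|_{L^{r'}(D)}$. By the Hahn--Banach theorem it equals $-\int_Db_0\cdot\nabla f$ for some real $b_0\in L^r(D)$. The fields $1_\Omega b_j+1_Db_0$ are the required extensions.
\end{proof}

For an admissible triple, put $Z=b/2-\i A$ and $V=|A|^2+\i b\cdot A+q$. Since $\dv b=0$,
\[
Lu=-\Delta u+Z\cdot\nabla u+\dv(Zu)+Vu .
\]
The transpose $L^t$ is obtained by changing the sign of $Z$. It is the operator of the admissible triple $(-A,-b,q)$.

\begin{lemma}\label{lem:identity}
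Under the hypothesis of Theorem \ref{th:precise}, if $L_1u=0$ and $L_2^tv=0$ in $B_2$, then
\begin{equation}\label{id:integral}
\int(Z_1-Z_2)\cdot(v\nabla u-u\nabla v)+(V_1-V_2)uv=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell_j(y,z)=\int\nabla y\cdot\nabla z+Z_j\cdot(z\nabla y-y\nabla z)+V_jyz$, and let $\vartheta\in C_c^\infty(B_2)$ equal $1$ near $\overline{B_1}$. Let $u_2$ correspond to $u$. Then $\ell_1(u,\vartheta v)=\ell_2(u_2,\vartheta v)=0$, and $\ell_2(u-u_2,\vartheta v)=\ell_2(u-u_2,v)=0$. Thus $(\ell_1-\ell_2)(u,\vartheta v)=0$.
\end{proof}

\section{A counting lemma and the time-dependent problem}\label{sec:time}

\subsection{The counting lemma}
Let $\omega(D)\ge0$ be a Fourier multiplier on $\R^n$ or on a torus, and let $y^{\le\lambda}$ be the part of $y$ with frequencies in $\{\omega\le\lambda\}$.

\begin{lemma}[Rumin]\label{lem:rumin}
Let $s,\nu,K>0$. Assume that $\sum_{j=1}^d|y_j^{\le\lambda}(x)|^2\le K\lambda^\nu$ for all $x$ and $\lambda>0$. Then $\rho=\sum_j|y_j|^2$ satisfies
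\[
\int\rho^{1+2s/\nu}\le C_{s,\nu}K^{2s/\nu}\sum_{j=1}^d\|\omega(D)^sy_j\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
If $K\lambda^\nu\le\rho(x)/4$, the triangle inequality gives $\sum_j|y_j-y_j^{\le\lambda}|^2(x)\ge\rho(x)/4$. Integrate against $\dd(\lambda^{2s})\,\dd x$ and use Plancherel's identity.
\end{proof}

We shall repeatedly use two elementary facts. Let $c^1,\dots,c^J$ be the standard basis of $\C^J$, let $\Pi$ be an orthogonal projection of $\C^J$, and let $S$ be a linear map from $\C^J$ to a Hilbert space. Then
\begin{equation}\label{in:HS}
\sum_l\|S\Pi c^l\|^2\le\sum_l\|Sc^l\|^2,\qquad\sum_l\|S\Pi c^l\|^2\le\|S\|^2\operatorname{rank}\Pi .
\end{equation}

\subsection{An energy estimate on a large subspace}
In the rest of this section $n\ge2$, $p=(n+2)/2$ and $\overline\Omega\subset B_1$. The fields are extended by zero, $\mathcal L=\partial_t-\Delta+b\cdot\nabla$, and $\|\cdot\|_2$ is the norm of $L^2((0,T)\times\R^n)$.

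For bounded, compactly supported $f$, the problem $\mathcal Lu=f$, $u(0)=0$ has a bounded solution in $L^2(0,T;H^1(\R^n))$. It is obtained by mollifying $b$ and using the maximum principle. For such solutions, $b\cdot\nabla u=\dv(bu)\in L^2(0,T;H^{-1})$. Hence the energy identity holds and the solution is unique. Far from the origin $u$ solves the heat equation, so $u$ and $\nabla u$ decay faster than any exponential.

\begin{lemma}\label{lem:energy}
Let $1\le M\le\tau$ and $\sigma=\tau-M$. Let $\mathcal R$ be a finite-dimensional space of bounded functions $r$, with $r(0)=0$, such that
\[
w=e^{-\tau^2t-\sigma x_1}r\in L^2(0,T;H^1(\R^n)),\qquad F=e^{-\tau^2t-\sigma x_1}\mathcal Lr\in L^2 .
\]
Then $\|w\|_2\le C\tau^{-1}\|F\|_2$ on a subspace of $\mathcal R$ of codimension at most $C\tau^p\int_{\{|b|>M/4\}}|b|^p$. The constant depends only on $n$.
\end{lemma}

\begin{proof}
We have
\[
\partial_tw-\Delta w+(b-2\sigma e_1)\cdot\nabla w+(\tau^2-\sigma^2+\sigma b\cdot e_1)w=F,
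\]
and $\tau^2-\sigma^2\ge M\tau$. Put $U=\tau|b|1_{\{|b|>M/4\}}$, $\mathcal U=\iint U|w|^2$ and $\mathcal F=\tau^{-1}\|F\|_2^2$. Since $\dv b=0$, the energy identity gives
\begin{equation}\label{in:energy}
\sup_t\|w(t)\|_{L^2}^2+\|\nabla w\|_2^2+\tau\|w\|_2^2\le C(\mathcal U+\mathcal F).
\end{equation}
Split $\mathcal R=\mathcal R_+\oplus\mathcal R_-$ so that the Hermitian form $\mathcal U-\mathcal F$ is positive definite on $\mathcal R_+$ and non-positive on $\mathcal R_-$. The claimed estimate holds on $\mathcal R_-$.

Let $w_1,\dots,w_d$ correspond to a $\mathcal U$-orthonormal basis of $\mathcal R_+$. By \eqref{in:energy}, $\|\sum c_jw_j(t)\|_{L^2}\le C|c|$ for all $t$ and $c\in\C^d$. With $\omega(\xi)=|\xi|$, duality then gives $\sum_j|w_j(t)^{\le\lambda}|^2\le C\lambda^n$. Apply Lemma \ref{lem:rumin} with $s=1$ and integrate in time. We obtain
\[
\iint\rho^{1+2/n}\le C\sum_j\|\nabla w_j\|_2^2\le Cd .
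\]
As $p'=1+2/n$, we have $d=\iint U\rho\le C\|U\|_{L^p}d^{1/p'}$, that is, $d\le C\|U\|_{L^p}^p$.
\end{proof}

\subsection{Proof of Theorem \ref{th:time}}
Write $x=(x_1,x')$ and $Xh=\int_\R h\,\dd x_1$. Choose real $b_j^m\in C_c^\infty((0,T)\times B_1)$ converging to $b_j$ in $L^2$. Fix $K>0$, a function $\chi_0\in C_c^\infty(\R;[0,1])$ equal to $1$ near $0$, and $\chi_1\in C_c^\infty((0,T)\times\R^{n-1})$. Let $\varrho(x_1)$ be smooth, equal to $1$ for $x_1\le1$ and to $0$ for $x_1\ge2$. Define
\[
\chi^m=\chi_1\,\chi_0\big(X(|b_1^m|^2+|b_2^m|^2)/K\big),\qquad
a_j^m=\chi^m\varrho\exp\Big(-\frac12\int_{x_1}^\infty e_1\cdot b_j^m\Big).
\]
Then $|a_j^m|\le C_K$, uniformly in $m$, and $-2\partial_1a_j^m+(e_1\cdot b_j^m)a_j^m=-2\chi^m\varrho'$.

For $(\xi_0,\xi')\in\Z\times\Z^{n-1}$ with $|\xi_0|\le\tau^{3/2}$ and $|\xi'|\le\tau^{1/2}$, consider the solution of the heat equation
\[
e^{(\tau^2+\i\xi_0)t+\zeta\cdot x},\qquad\zeta=\Big(\sqrt{\tau^2+|\xi'|^2+\i\xi_0},\ \i\xi'\Big).
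\]
Here $\tau\le\re\zeta_1\le\tau+1$ and $|\zeta-\tau e_1|\le C\tau^{1/2}$. The number $J$ of these functions is comparable to $\tau^p$. Let $E_c$ be their linear combination with coefficients $c\in\C^J$. Let $u_{j,c}$ solve $\mathcal L_ju_{j,c}=-2\tau\chi^m\varrho'E_c$ with zero initial value, and put $r_{j,c}=u_{j,c}-a_j^mE_c$.

The source is independent of $j$ and vanishes in $\Omega$. Replace $u_{1,c}$ inside $\Omega$ by a solution for $b_2$ with the same lateral data. By uniqueness the resulting function is $u_{2,c}$. Therefore
\begin{equation}\label{id:downstream}
(a_1^m-a_2^m)E_c=r_{2,c}-r_{1,c}\qquad\text{in }D=\{0<t<T,\ -2<x_1<-1\}.
\end{equation}
For a basis vector $c^l$, the transport equation gives
\[
|\mathcal L_jr_{j,c^l}|\le|E_{c^l}|\big(C_K\tau|b_j-b_j^m|+C_{K,m}\tau^{1/2}(1+|b_j|)\big).
\]
The left-hand side is supported where $x_1\le2$ and $(t,x')\in\supp\chi_1$. So the function $F$ of Lemma \ref{lem:energy} satisfies
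\begin{equation}\label{in:residual}
\tau^{-1}\|F_{j,c^l}\|_2\le C_{K,M}\|b_j-b_j^m\|_2+C_{K,M,m}\tau^{-1/2}.
\end{equation}

Let $\Pi$ project onto a subspace of $\C^J$ on which Lemma \ref{lem:energy} applies for both $j=1$ and $j=2$. We may take its codimension to be at most $C\eta_MJ$, where $\eta_M=\sum_j\int_{\{|b_j|>M/4\}}|b_j|^p$. Define
\[
Sc=e^{-\tau^2t-\tau x_1}(a_1^m-a_2^m)E_c\in L^2(D).
\]
Parseval's identity in $(t,x')$ gives $\|S\|\le C_K$. Also $\|Sc^l\|\ge e^{-2}\|a_1^m-a_2^m\|_{L^2(D)}$.

We bound $\sum_l\|S(1-\Pi)c^l\|^2$ by the second inequality in \eqref{in:HS}. We bound $\sum_l\|S\Pi c^l\|^2$ by \eqref{id:downstream}, Lemma \ref{lem:energy}, the first inequality in \eqref{in:HS}, and \eqref{in:residual}. Dividing by $J$ and letting $\tau\to\infty$, we find
\[
\|a_1^m-a_2^m\|_{L^2(D)}^2\le C_K\eta_M+C_{K,M}\sum_j\|b_j-b_j^m\|_2^2 .
\]
Let $m\to\infty$ and then $M\to\infty$. Since $K$ and $\chi_1$ are arbitrary, $e^{-X(e_1\cdot b_1)/2}=e^{-X(e_1\cdot b_2)/2}$ almost everywhere. The fields are real, so $X(e_1\cdot(b_1-b_2))=0$.

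We can replace $e_1$ by each vector in a countable dense set of directions. For almost every $t$, the spatial Fourier transform of $b_1-b_2$ at $\xi$ is therefore parallel to $\xi$. By incompressibility it is also orthogonal to $\xi$, and so it vanishes.\qed

\section{Estimates on subspaces of small codimension}\label{sec:estimates}

We return to an admissible triple and to the exponent $p>n/2$. The conjugated operator is now far from coercive, and no analogue of \eqref{in:energy} is available. We treat separately the scales below and above $1/\tau$.

\subsection{Local estimates}
We use the magnetic Cwikel--Lieb--Rozenblum inequality \cite{AHS,F1}. It states that, for $n\ge3$, real $A\in L^2_{\rm loc}(\R^n)$ and $0\le U\in L^{n/2}(\R^n)$, the inequality $\int U|y|^2\le\int|\nabla_Ay|^2$ holds on a subspace of the form domain of codimension at most $C_n\int U^{n/2}$. The form domain contains the compactly supported functions in $H^1\cap L^\infty$. For a cube $Q$, we denote by $tQ$ its concentric dilate.

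\begin{lemma}\label{lem:local}
Let $Q$ be a unit cube and $\mathfrak m=2+\int_{3Q}(|A|^2+|b|^p+q_-^p)$. Every solution of $Lu=0$ near $3Q$ satisfies
\begin{equation}\label{in:local}
\sup_Q|u|+\|\nabla u\|_{L^2(Q)}\le C\mathfrak m^C\|u\|_{L^1(3Q)} .
\end{equation}
For every integer $I\ge1$, the same bound holds with an additional factor $2^{-I}$ on a subspace of solutions of codimension at most $CI^{n+1}\mathfrak m^{n/(2p)}$. The constants depend only on $n$ and $p$. Only the values of the coefficients in $3Q$ are involved.
\end{lemma}

\begin{proof}
Test the equation with $\vartheta^2|u|^{2\ell}\bar u$, where $\ell\ge0$ and $\vartheta\in C_c^\infty(3Q;[0,1])$, and take real parts. We have $\re(\bar u\nabla_Au)=|u|\nabla|u|$, so $|\nabla|u||\le|\nabla_Au|$. Since $\dv b=0$, the drift contributes $-(\ell+1)^{-1}\int\vartheta\,b\cdot\nabla\vartheta\,|u|^{2\ell+2}$. Hence
\begin{equation}\label{in:cacc}
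\int\vartheta^2|u|^{2\ell}|\nabla_Au|^2\le C\int\big(|\nabla\vartheta|^2+|b||\nabla\vartheta|+q_-\vartheta^2\big)|u|^{2\ell+2}.
\end{equation}
For $y=|u|^{\ell+1}$, Sobolev's and H\"older's inequalities give
\[
\|\vartheta y\|_{L^{2n/(n-2)}}^2\le C(\ell+1)^2(1+\|\nabla\vartheta\|_\infty)^2\,\mathfrak m\,\|y\|_{L^{2p'}(\supp\vartheta)}^2 .
\]
As $p'<n/(n-2)$, Moser's iteration and the usual lowering of the exponent yield
\begin{equation}\label{in:moser}
\sup_{tQ}|u|\le C\big(\mathfrak m/(t'-t)\big)^C\|u\|_{L^1(t'Q)},\qquad1\le t<t'\le3 .
\end{equation}
Combine this with \eqref{in:cacc} for $\ell=0$ and with $|\nabla u|\le|\nabla_Au|+|A||u|$. We obtain \eqref{in:local}, even with $\frac32Q$ in place of $3Q$.

Next choose cutoffs $\vartheta_0,\dots,\vartheta_I$ supported in $2Q$, with $\vartheta_0=1$ on $\frac32Q$, $\vartheta_{i+1}=1$ on $\supp\vartheta_i$, and $|\nabla\vartheta_i|\le CI$. By \eqref{in:cacc},
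\[
E_i:=\|\nabla_A(\vartheta_iu)\|_{L^2}^2\le\int_{\supp\vartheta_i}U|u|^2,\qquad U=C(I^2+I|b|+q_-)1_{2Q}.
\]
Apply the Cwikel--Lieb--Rozenblum inequality to $16U$ and $\vartheta_{i+1}u$. After imposing at most $CI^n\mathfrak m^{n/(2p)}$ linear conditions on $u$, we get $E_i\le E_{i+1}/16$. Do this for every $i<I$. By Poincar\'e's inequality for $|\vartheta_0u|$ and \eqref{in:moser},
\[
\|u\|_{L^2(\frac32Q)}^2\le CE_0\le C16^{-I}I^2\mathfrak m\sup_{2Q}|u|^2\le C4^{-I}\mathfrak m^C\|u\|_{L^1(3Q)}^2 .
\]
The version of \eqref{in:local} with $\frac32Q$ finishes the proof.
\end{proof}

\subsection{Norms at the scale $1/\tau$}\label{sec:norms}
Fix $\beta\in[1/2,1)$ and a \emph{majorant}, that is, a function $W\in L^2(B_2)$ with
\[
W^2\ge1+|A|^2+|b|^2+|b|^p+|V|+q_-^p .
\]
Let $\tau$ be a large integer and $N=\tau^{n-2}$. Divide $[-\pi,\pi]^n$ into cubes of side $2\pi/\tau$, and let $\mathcal Q$ consist of those that meet $B_1$. We denote the centre of $Q$ by $x_Q$, and the $L^2$ norm over the union of these cubes by $\|\cdot\|$. Given $y$, define three step functions by their values on $Q\in\mathcal Q$:
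\[
[y]=\frac1{|Q|}\int_Q|y|,\qquad[y]_3=\frac1{|3Q|}\int_{3Q}|y|,\qquad\langle y\rangle=\sup_Q|y|+\tau^{-1}\big[|\nabla y|^2\big]^{1/2}.
\]
Put $W_\tau=[W^2]_3^{1/2}$ and $\widetilde W_\tau=\sum_{Q\in\mathcal Q}W_\tau(x_Q)1_{3Q}$. The functions $\widetilde W_\tau^2$ are dominated by local averages of the fixed integrable function $W^2$. They are therefore bounded in $L^1$ and uniformly integrable:
\begin{equation}\label{lim:UI}
\mathfrak e(\Lambda):=\sup_\tau\int_{\{\widetilde W_\tau>\Lambda\}}\widetilde W_\tau^2\longrightarrow0\qquad\text{as }\Lambda\to\infty .
\end{equation}
Given $\kappa\in(0,1]$ and $\tau\ge1/\kappa$, we set
\[
\alpha=\min(W_\tau,\kappa\tau)\ge1,\qquad\|y\|_*=\|\alpha^\beta[y]_3\|,\qquad\|\f\|_{**}=\|\alpha^{\beta-1}[\f]\| .
\]
The last norm is used for pairs $\f=(f,F)\in L^1(B_1;\C\times\C^n)$. Note that
\begin{equation}\label{in:hilbert}
\|y\|_*^2\le C\int\widetilde W_\tau^{2\beta}|y|^2,\qquad\|y\|_*\le C\tau^\beta\|y\|_{L^2(B_2)} .
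\end{equation}

\begin{corollary}\label{cor:good}
Fix $\kappa$. As $\tau\to\infty$, the space of solutions of $Lu=0$ in $B_2$ has a subspace $\mathcal S_\tau$ of codimension $o(N)$ on which
\begin{equation}\label{in:good}
W_\tau^2\langle u\rangle\le C\alpha^2[u]_3,\qquad C=C(n,p).
\end{equation}
\end{corollary}

\begin{proof}
Let $t\ge1$ be the value of $W_\tau/\alpha$ on $Q$. Rescale $Q$ to unit size. With $h=2\pi/\tau\le1$, the coefficients become $hA$, $hb$ and $h^2q$. Since $h^p|b|^p\le1+h^2(|b|^2+|b|^p)$, we have $\mathfrak m\le C(1+W_\tau^2/\tau^2)\le Ct^2$.

If $t=1$, use \eqref{in:local}. If $t>1$, use the second part of Lemma \ref{lem:local}, with $I$ a large multiple of $\log(2t)$. This gives $\langle u\rangle\le Ct^{-2}[u]_3$ on $Q$. The number of conditions is at most $C\log^{n+1}(2t)\,t^{n/p}\le Ct^2$, because $n/p<2$. Their total number is at most
\[
C(\kappa\tau)^{-2}\sum_{W_\tau(x_Q)>\kappa\tau}W_\tau(x_Q)^2\le C\kappa^{-2}N\,\mathfrak e(\kappa\tau)=o(N).\qedhere
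\]
\end{proof}

\subsection{A right inverse of the Laplacian}
Let $0<\delta<1$ and $\tau\ge12\delta^{-2}$. For integers $|k|\le3/\delta$, let $1_k$ be the indicator of the slab $k\delta\le x_1<(k+1)\delta$, and put
\[
\phi=\tau x_1+x_1^2/\delta^2,\qquad\sigma_k=\tau+2k/\delta\in[\tau/2,2\tau],\qquad\gamma_k=e^{-(x_1/\delta-k)^2}.
\]
Then $e^{-\phi+\sigma_kx_1}=e^{k^2}\gamma_k$ and $\sum_k\gamma_k\le C$. Both $e^\phi$ and $\gamma_k$ vary by a bounded factor on each $3Q$.

On $[-\pi,\pi]^n$ we use the basis $e^{\i\xi\cdot x}$, $\xi\in\Z^n+e_1/2$. The operator $-e^{-\sigma_kx_1}\Delta e^{\sigma_kx_1}$ has symbol
\[
P_k(\xi)=|\xi|^2-\sigma_k^2-2\i\sigma_k\xi_1,\qquad\text{and}\qquad\omega_k:=|P_k|/\sigma_k\ge2|\xi_1|\ge1 .
\]
Let $\mathcal T$ be the span of the basis functions with $|\xi|\le8\tau$, and write $\|y\|_{k,s}=\|\omega_k(D)^sy\|_{L^2}$. A frequency with $\omega_k\le\lambda$ lies within $2\lambda$ of the $(n-2)$-sphere $\{\xi_1=0,\ |\xi|=\sigma_k\}$. So $\mathcal T$ has at most $CN\lambda^2$ such frequencies. Summing dyadically over the frequencies of $\mathcal T$, we get
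\begin{equation}\label{in:count}
\sum_{\omega_k(\xi)\le\lambda}\omega_k(\xi)^{-2s}\le C_sN\lambda^{2-2s},\qquad0<s<1 .
\end{equation}

\begin{lemma}\label{lem:low}
Let $0<s<1$ and $\epsilon,\eta>0$. For all sufficiently small $\delta$ and all large $\tau$, there are subspaces $Y_k^s\subset\mathcal T$ with $\sum_k\codim Y_k^s\le\eta N$ such that, for $y\in Y_k^s$,
\[
\sum_{Q\in\mathcal Q}|Q|\,\gamma_k(x_Q)W_\tau(x_Q)^{2s}\sup_{3Q}\big(|y|+\tau^{-1}|\nabla y|\big)^2\le\epsilon^2\|y\|_{k,s}^2 .
\]
\end{lemma}

\begin{proof}
By Sobolev's embedding on each $3Q$, the left-hand side is at most $C\int\gamma_k\widetilde W_\tau^{2s}\sum_{|\nu|\le n+1}|\tau^{-|\nu|}\partial^\nu y|^2$. The operators $\tau^{-|\nu|}\partial^\nu$ are uniformly bounded on $(\mathcal T,\|\cdot\|_{k,s})$. After adjusting $\epsilon$ and $\eta$ and intersecting preimages, it suffices to estimate $\int\gamma_k\widetilde W_\tau^{2s}|y|^2$.

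Fix $\Lambda>0$. We use H\"older's inequality in $x_1$, the bound $\|\gamma_k\|_{L^{1/s}(\R)}\le C\delta^s$, and the one-dimensional embedding $H^s\subset L^{2/(1-s)}$. They show that the region $\widetilde W_\tau\le\Lambda$ contributes at most $C\Lambda^{2s}\delta^s\|y\|_{k,s}^2$.

For the remaining region, put $U_k=\gamma_k\widetilde W_\tau^{2s}1_{\{\widetilde W_\tau>\Lambda\}}$. Let $y_1,\dots,y_{d_k}$ be $\|\cdot\|_{k,s}$-orthonormal eigenfunctions for the eigenvalues larger than $\epsilon^2/2$ of the form $\int U_k|y|^2$ on $\mathcal T$. Bessel's inequality and \eqref{in:count} give $\sum_j|y_j^{\le\lambda}|^2\le CN\lambda^{2-2s}$. By Lemma \ref{lem:rumin}, $\int\rho^{1/(1-s)}\le CN^{s/(1-s)}d_k$. Consequently
\[
\tfrac12\epsilon^2d_k\le\int U_k\rho\le C\|U_k\|_{L^{1/s}}N^sd_k^{1-s},\qquad\text{so}\qquad d_k\le C\epsilon^{-2/s}N\int U_k^{1/s}.
\]
Since $\sum_k\gamma_k^{1/s}\le C$, we obtain $\sum_kd_k\le C\epsilon^{-2/s}N\mathfrak e(\Lambda)$. Choose first $\Lambda$ large, using \eqref{lim:UI}, and then $\delta$ small. The orthogonal complement of the $y_j$ is the required subspace.
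\end{proof}

For a pair $\f=(f,F)\in L^1(B_2;\C\times\C^n)$, define
\[
\G\f=\sum_ke^{\sigma_kx_1}P_k(D)^{-1}e^{-\sigma_kx_1}\big(\tau1_kf+\dv(1_kF)\big).
\]
Then $-\Delta\G\f=\tau f+\dv F$ in $B_2$. For fixed $\tau$ and $\delta$, the map $\G$ is bounded from $L^1$ to $L^1$ and from $L^2$ to $H^1$, and $f\mapsto\G(f,0)$ is bounded from $L^2$ to $H^2$. Since $|P_k|\ge\tau/2$, we also have
\begin{equation}\label{in:crude}
\|e^{-\phi}\G(f,0)\|_{L^2(B_2)}\le C_\delta\|e^{-\phi}f\|_{L^2(B_2)} .
\end{equation}

\begin{proposition}\label{prop:inverse}
Let $\epsilon,\eta>0$. If $\delta$ and $\kappa$ are small enough, then for all large $\tau$ there is a subspace of $L^1(B_1;\C\times\C^n)$, of codimension at most $\eta N$, on which
\[
\|e^{-\phi}\G\f\|_*\le\epsilon\|e^{-\phi}\f\|_{**}.
\]
\end{proposition}

\begin{proof}
Commuting the exponentials with the divergence, we find
\[
e^{-\phi}\G\f=\sum_k\gamma_ky_k,\qquad y_k=P_k(D)^{-1}(\tau f_k+\dv F_k),
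\]
where $\f_k=(f_k,F_k)=1_k\gamma_k^{-1}e^{-\phi}(f+\tau^{-1}\sigma_kF\cdot e_1,\,F)$. Since $|\f_k|\le C1_ke^{-\phi}|\f|$, we have
\begin{gather}
\sum_k\|\f_k\|_{**}^2\le C\|e^{-\phi}\f\|_{**}^2,\label{in:slabs1}\\
\|e^{-\phi}\G\f\|_*^2\le C\sum_k\sum_{Q\in\mathcal Q}|Q|\,\big(\gamma_k\alpha^{2\beta}[y_k]_3^2\big)(x_Q).\label{in:slabs2}
\end{gather}
The second bound follows from the Cauchy--Schwarz inequality and $\sum_k\gamma_k\le C$. Let $\psi\in C_c^\infty(B_8;[0,1])$ equal $1$ on $B_4$. Split $y_k=y_k'+y_k''$, with $y_k'=\psi(D/\tau)y_k$.

\emph{High frequencies.} The function
\[
(1-\psi(\xi))\big/\big(|\xi|^2-\sigma_k^2/\tau^2-2\i\xi_1\sigma_k/\tau\big)
\]
is a symbol of order $-2$, with uniform bounds. Hence this function and its products with the $\xi_j$ are Fourier transforms of functions that are bounded in $L^1(\R^n)$. Thus $y_k''$ is $\tau^{-1}$ times the convolution of the extension of $\f_k$, antiperiodic in $x_1$ and periodic in the other variables, with a kernel of bounded $L^1$ norm. A translate of $3Q$ meets a bounded number of cubes of the grid, so Minkowski's inequality gives $\|[y_k'']_3\|\le C\tau^{-1}\|[\f_k]\|$. As $\alpha\le\kappa\tau$, it follows that
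\[
\|y_k''\|_*\le C(\kappa\tau)^\beta\tau^{-1}(\kappa\tau)^{1-\beta}\|\f_k\|_{**}=C\kappa\|\f_k\|_{**}.
\]

\emph{Low frequencies.} Put $S_k=\psi(D/\tau)(f_k+\tau^{-1}\dv F_k)\in\mathcal T$, so that $\|y_k'\|_{k,\beta}\le2\|S_k\|_{k,\beta-1}$. Apply Lemma \ref{lem:low} with $s=\beta$ and $s=1-\beta$, with a parameter $\epsilon_1$, and with $\eta/2$. Let $Y_k'=\{v\in\mathcal T:\psi(D/\tau)v\in Y_k^{1-\beta}\}$. We impose two conditions for each $k$:
\begin{itemize}
\item $y_k'\in Y_k^\beta$;
\item $\int S_k\bar v=0$ for all $v\in\mathcal T$ that are $\|\cdot\|_{k,1-\beta}$-orthogonal to $Y_k'$.
\end{itemize}
In total these are at most $\eta N$ linear conditions on $\f$. By the second one, $\|S_k\|_{k,\beta-1}$ is the supremum of $|\int S_k\bar v|$ over the $v\in Y_k'$ with $\|v\|_{k,1-\beta}\le1$. For such $v$, and with $\tilde v=\psi(D/\tau)v$,
\[
\Big|\int S_k\bar v\Big|\le\sum_{Q\in\mathcal Q}|Q|\,[\f_k](x_Q)\sup_Q\big(|\tilde v|+\tau^{-1}|\nabla\tilde v|\big)\le C\epsilon_1\|\f_k\|_{**}.
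\]
Here we used Lemma \ref{lem:low}, the inequality $\alpha\le W_\tau$, and the fact that $\gamma_k$ is bounded below on the cubes that meet the $k$th slab. By the first condition, the contribution of $y_k'$ to \eqref{in:slabs2} is at most $C\epsilon_1^4\|\f_k\|_{**}^2$.

Summing in $k$ with \eqref{in:slabs1}, we get the claimed inequality with constant $C(\epsilon_1^2+\kappa)$, where $C$ is independent of $\delta$. Take $\epsilon_1$ and $\kappa$ small.
\end{proof}

\section{Complex geometrical optics and the proof of Theorem \ref{th:precise}}\label{sec:cgo}

\subsection{The amplitudes}
For a unit vector $\theta\perp e_1$, put $\mu_\theta=e_1+\i\theta$ and
\[
\mathcal C_\theta h(x)=\frac1{2\pi}\int_{\R^2}\frac{h(x-y_1e_1-y_2\theta)}{y_1+\i y_2}\,\dd y,\qquad
\mathcal R_\theta h(x)=\int_{\R^2}h(x-y_1e_1-y_2\theta)\,\dd y .
\]
Then $\mu_\theta\cdot\nabla\mathcal C_\theta h=h$ and $\mu_\theta\cdot\nabla\mathcal R_\theta h=0$. The maps $\mathcal C_\theta:L^2(B_1)\to L^2(B_2)$ and $\mathcal R_\theta:L^1(B_1)\to L^1(B_2)$ are uniformly bounded. By density, they are strongly continuous in $\theta$.

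Let $\Sigma$ be a plane parallel to $e_1$ and $\theta$, and let $h$ be supported in $B_1$. The planar Cauchy transform satisfies $\|\mathcal C_\theta h\|_{H^1(\Sigma\cap B_2)}\le C\|h\|_{L^2(\Sigma)}$. By Trudinger's inequality,
\begin{equation}\label{in:trudinger}
\int_{\Sigma\cap B_2}e^{r|\mathcal C_\theta h|}\le C(r,K)\qquad\text{if }r<\infty\text{ and }\|h\|_{L^2(\Sigma)}^2\le K .
\end{equation}

Fix $K>0$, a vector $\xi\perp e_1,e_2$, and $\chi_0$ as in Section \ref{sec:time}. With $\mu=\mu_{e_2}$, define
\[
\chi=\chi_0\big(\mathcal R_{e_2}(|Z_1|^2+|Z_2|^2)/K\big),\qquad
a=e^{\i\xi\cdot x}\chi e^{\mathcal C_{e_2}(\mu\cdot Z_1)},\qquad
\tilde a=\chi e^{-\mathcal C_{e_2}(\mu\cdot Z_2)} .
\]
Choose $Z_j^m\in C_c^\infty(B_1)$ with $\|Z_j-Z_j^m\|_{L^2}\le4^{-m}$. Define $a_\theta^m$ and $\tilde a_\theta^m$ by the same formulas, with $Z_j$, $e_2$, $\xi$ replaced by $Z_j^m$, $\theta$, $\xi-(\xi\cdot\theta)\theta$. For fixed $m$ these functions are smooth, uniformly in $\theta$, and
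\begin{equation}\label{eq:transport}
\mu_\theta\cdot(\nabla-Z_1^m)a_\theta^m=0,\qquad\mu_\theta\cdot(\nabla+Z_2^m)\tilde a_\theta^m=0 .
\end{equation}
By \eqref{in:trudinger}, they are bounded in each $L^r(B_2)$, $r<\infty$, uniformly in $m$ and $\theta$. As $m\to\infty$ and $\theta\to e_2$, they converge to $a$ and $\tilde a$ in measure, and hence in $L^2(B_2)$.

Let $W$ be a majorant for both triples. Since $\sum_m2^m|Z_j-Z_j^m|\in L^2$, we may enlarge $W$ so that
\begin{equation}\label{in:majorant}
|Z_j-Z_j^m|\le2^{-m}W\qquad\text{for all }m\text{ and }j=1,2 .
\end{equation}

\subsection{The exact solutions}

\begin{proposition}\label{prop:cgo}
Fix $\beta\in[1/2,1)$ and $W$ as above. For every $\varepsilon\in(0,1)$ there are an integer $\tau>1/\varepsilon$, a unit vector $\theta\perp e_1$ with $|\theta-e_2|\le\varepsilon$, and solutions
\[
u=e^{\tau\mu_\theta\cdot x}w,\qquad v=e^{-\tau\mu_\theta\cdot x}\tilde w
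\]
of $L_1u=0$ and $L_2^tv=0$ in $B_2$, such that
\begin{equation}\label{in:cgo}
\|w-a\|_{L^2(B_1)}\le C\varepsilon,\qquad\|W_\tau^\beta\langle w\rangle\|\le C,\qquad\tau^{-1}\|W_\tau\langle w\rangle\|^2\le C\varepsilon .
\end{equation}
The same bounds hold for $\tilde w$ and $\tilde a$. The constant $C$ is independent of $\varepsilon$.
\end{proposition}

\begin{proof}
We describe the construction of $u$. That of $v$ is the same after the reflection $x\mapsto-x$, and the parameters are chosen to suit both.

\emph{Step 1: the parameters.} Choose $a^0\in C_c^\infty(\R^n)$ with $\|a-a^0\|_{L^2(B_2)}\le\varepsilon$. Choose a cap $\Theta$ in the unit sphere of $e_1^\perp$, centred at $e_2$ and of radius at most $\varepsilon$, such that
\begin{equation}\label{in:cap}
\|a_\theta^m-a^0\|_{L^2(B_2)}\le2\varepsilon\qquad\text{for }\theta\in\Theta\text{ and all large }m .
\end{equation}
For large $\tau$, the cap contains $\tau^{-1}$-separated points $\theta_1,\dots,\theta_J$ with $J\ge c_\Theta N$. Take $\eta>0$ with $(1+\|a^0\|_\infty^2)\eta\le c_\Theta\varepsilon^2$. Fix $\delta$ by Proposition \ref{prop:inverse}, for this $\eta$ and a small $\epsilon=\epsilon(n,p)$ to be specified in Step 3. We then take $m$ large and $\kappa=2^{-m}$. Finally we take $\tau$ large.

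Write $Z^\sharp=Z_1^m$ and $Z^\flat=Z_1-Z^\sharp$, and introduce the pairs
\[
\P^\sharp y=\big(-\tau^{-1}(\dv Z^\sharp)y,\ 2Z^\sharp y\big),\qquad
\P^\flat y=\big(\tau^{-1}(Z^\flat\cdot\nabla y+V_1y),\ Z^\flat y\big).
\]
Under the map $(f,F)\mapsto\tau f+\dv F$, the pair $\P^\sharp y$ becomes $(L^\sharp+\Delta)y$ and $\P^\flat y$ becomes $(L_1-L^\sharp)y$. Here $L^\sharp=-\Delta+2Z^\sharp\cdot\nabla+(\dv Z^\sharp)$. For $c\in\C^J$, put
\[
U_c=\sum_{l=1}^Jc_l\,e^{\tau\mu_{\theta_l}\cdot x}a_{\theta_l}^m .
\]
By \eqref{eq:transport}, $|L^\sharp U_{c^l}|\le C_me^{\tau x_1}$ in $B_2$.

\emph{Step 2: a space of exact solutions.} Let $\mathcal V$ be the space of pairs $(u,c)$, with $u\in H^1_{\rm loc}\cap L^\infty_{\rm loc}(B_2)$ and $c\in\C^J$, such that $r=u-U_c$ satisfies
\begin{equation}\label{eq:integral}
r+\G(\P^\sharp r+\P^\flat u)=-\G(\tau^{-1}1_{B_2}L^\sharp U_c,0)\qquad\text{in }B_2 .
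\end{equation}
Applying $-\Delta$ shows that $L_1u=0$. We claim that $\dim\mathcal V\ge J$.

Keep all parameters and $Z^\sharp$ fixed, and mollify $(A_1,b_1,q_1)$. The mollified triples are admissible, with bounded norms. For each of them, $u\mapsto\G(\P^\sharp u+\P^\flat u)$ is compact on $H^1(B_2)$. Thus \eqref{eq:integral} describes the kernel of a Fredholm operator of index $J$ from $H^1(B_2)\times\C^J$ to $H^1(B_2)$. By elliptic regularity, the functions in this kernel are smooth. A pair in the kernel is determined by $u|_{B_1}$ and $c$. We can therefore choose $J$ pairs that are orthonormal in $L^2(B_{3/2})\times\C^J$.

Uniformly in the mollification, the rescaled estimate \eqref{in:local} bounds these functions in $H^1\cap L^\infty(B_1)$. Equation \eqref{eq:integral} then bounds them in $L^1(B_2)$, and \eqref{in:local} bounds them in $H^1\cap L^\infty$ on compact subsets of $B_2$. Along a subsequence they converge weakly in $H^1_{\rm loc}$, strongly in $L^2_{\rm loc}$, and almost everywhere. The pairs $\P^\flat u$ converge weakly in $L^1$, because the mollified $Z_1$ and $V_1$ converge in $L^2$ and $L^1$ respectively. The limits are $J$ orthonormal elements of $\mathcal V$.

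\emph{Step 3: the remainder.} Let $\mathcal V'\subset\mathcal V$ consist of the pairs for which $u\in\mathcal S_\tau$ and $\P^\sharp r+\P^\flat u$ lies in the subspace of Proposition \ref{prop:inverse}. For large $\tau$, $\dim\mathcal V'\ge J-2\eta N$.

For large $\tau$ we also have $\sup_Q|Z^\sharp|\le[Z^\sharp]+C_m/\tau\le CW_\tau$ on each cube, and $\|Z^\sharp\|_\infty\le\kappa\tau$. Together with \eqref{in:majorant} and \eqref{in:good}, this gives, on $\mathcal V'$,
\[
[\P^\sharp r]\le C\alpha[r]_3,\qquad
[\P^\flat u]\le C(\kappa W_\tau+\tau^{-1}W_\tau^2)\langle u\rangle\le C\kappa\alpha[u]_3 .
\]
These constants depend only on $n$ and $p$. If $\epsilon(n,p)$ is small enough, then \eqref{eq:integral}, Proposition \ref{prop:inverse}, \eqref{in:hilbert} and \eqref{in:crude} imply
\[
\|e^{-\phi}r\|_*\le\tfrac14\|e^{-\phi}r\|_*+\tfrac14\kappa\|e^{-\phi}u\|_*+C_\delta\tau^{\beta-1}\|e^{-\phi}L^\sharp U_c\|_{L^2(B_2)} .
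\]
Substitute $u=U_c+r$, absorb the terms containing $r$, and remove the factor $e^{-x_1^2/\delta^2}$. We obtain
\begin{equation}\label{in:remainder}
\|e^{-\tau x_1}r\|_*\le C_\delta\big(\kappa\|e^{-\tau x_1}U_c\|_*+\tau^{\beta-1}\|e^{-\tau x_1}L^\sharp U_c\|_{L^2(B_2)}\big).
\end{equation}
If $c=0$, then $u=0$ in $B_1$, and so in $B_2$ by \eqref{eq:integral}. Hence $(u,c)\mapsto c$ maps $\mathcal V'$ isomorphically onto a subspace of $\C^J$ of codimension at most $2\eta N$. Let $\Pi$ be the orthogonal projection onto this subspace. Let $u_l=U_{\Pi c^l}+r_l$ be the solution that corresponds to $\Pi c^l$.

\emph{Step 4: averaging over the directions.} By \eqref{in:hilbert}, \eqref{in:HS} and H\"older's inequality,
\[
\sum_l\|e^{-\tau x_1}U_{\Pi c^l}\|_*^2\le C\sum_l\|\widetilde W_\tau\|_{L^2}^{2\beta}\|a_{\theta_l}^m\|_{L^{2/(1-\beta)}(B_2)}^2\le CJ .
\]
The last constant is independent of $m$, $\delta$ and $\varepsilon$, thanks to \eqref{in:trudinger}. Now \eqref{in:remainder} and \eqref{in:HS} give
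\[
\sum_l\|e^{-\tau x_1}r_l\|_*^2\le\big(C_\delta\kappa^2+C_{\delta,m}\tau^{2\beta-2}\big)J\le\varepsilon^2J,
\]
once $m$, and then $\tau$, are large enough.

Next write
\[
e^{-\tau x_1}U_c=a^0\sum_lc_le^{\i\tau\theta_l\cdot x}+\sum_lc_l(a_{\theta_l}^m-a^0)e^{\i\tau\theta_l\cdot x}.
\]
The frequencies $\tau\theta_l$ are $1$-separated. By Schur's test, the first term has norm at most $C\|a^0\|_\infty|c|$ in $L^2(B_2)$. Apply the second inequality in \eqref{in:HS} to this term, and the first inequality and \eqref{in:cap} to the other one. Then
\[
\sum_l\|e^{-\tau x_1}U_{(1-\Pi)c^l}\|_{L^2(B_2)}^2\le C\|a^0\|_\infty^2\eta N+C\varepsilon^2J\le C\varepsilon^2J .
\]
The functions $w_l=e^{-\tau\mu_{\theta_l}\cdot x}u_l$ satisfy
\[
w_l-a^0=e^{-\tau\mu_{\theta_l}\cdot x}\big(r_l-U_{(1-\Pi)c^l}\big)+(a_{\theta_l}^m-a^0).
\]
Collecting the estimates, we obtain
\[
\frac1J\sum_l\Big(\|w_l\|_*^2+\varepsilon^{-2}\|[w_l-a^0]\|^2\Big)\le C .
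\]
Add the corresponding inequality for $L_2^t$, and choose an index $l$ for which the summand is at most the average. Put $\theta=\theta_l$ and $w=w_l$.

Since $u_l\in\mathcal S_\tau$, we have $W_\tau^2\langle w\rangle\le C\alpha^2[w]_3$. Consequently
\[
\|W_\tau^\beta\langle w\rangle\|\le C\|w\|_*\le C,\qquad
\|W_\tau\langle w\rangle\|^2\le C(\kappa\tau)^{2-2\beta}\|w\|_*^2\le C\kappa\tau .
\]
We may assume that $\kappa\le\varepsilon$, so the last two bounds in \eqref{in:cgo} follow. Finally, for large $\tau$ we have $\|\langle a^0\rangle\|\le\|a^0\|_{L^2(B_2)}+1\le C$, and therefore
\[
\|w-a^0\|_{L^2(B_1)}^2\le\|[w-a^0]\|\,\big(\|\langle w\rangle\|+\|\langle a^0\rangle\|\big)\le C\varepsilon .
\]
This gives the first bound with $\varepsilon^{1/2}$ in place of $\varepsilon$. Running the argument with $\varepsilon^2$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:precise}}
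Put $Z=Z_1-Z_2$ and $V=V_1-V_2$. Insert the solutions of Proposition \ref{prop:cgo}, with $\beta=1/2$, into \eqref{id:integral}, and divide by $\tau$. We get
\[
\int Z\cdot H_\varepsilon=-\tau^{-1}\int Vw\tilde w,\qquad
H_\varepsilon=2\mu_\theta w\tilde w+\tau^{-1}(\tilde w\nabla w-w\nabla\tilde w).
\]
The right-hand side is $O(\varepsilon)$, by the third bound in \eqref{in:cgo}.

As $\varepsilon\to0$, the functions $w$ and $\tilde w$ converge in $L^2(B_1)$. The fields $\tau^{-1}\nabla w$ and $\tau^{-1}\nabla\tilde w$ are bounded in $L^2(B_1)$, and so they tend weakly to zero. Thus $H_\varepsilon\to2\mu a\tilde a$ as distributions in $B_1$. Moreover, the Cauchy--Schwarz inequality on each cube gives
\[
\int_{B_1}W|H_\varepsilon|\le C\|W_\tau^{1/2}\langle w\rangle\|\,\|W_\tau^{1/2}\langle\tilde w\rangle\|\le C .
\]
By \eqref{in:majorant}, replacing $Z$ with $Z_1^m-Z_2^m$ causes an error $O(2^{-m})$, uniformly in $\varepsilon$. Since $a\tilde a\in L^2(B_1)$, we conclude that
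\begin{equation}\label{id:limit}
\int e^{\i\xi\cdot x}\chi^2\,(\mu\cdot Z)\,e^{\mathcal C_{e_2}(\mu\cdot Z)}=0 .
\end{equation}

The last factor can be removed by the argument of \cite{Sun,ER}. Let $\Sigma$ be a plane parallel to $e_1,e_2$, with coordinate $z=x_1+\i x_2$. For $h\in C_c^\infty(\Sigma\cap B_1)$, the function $\Phi=\mathcal C_{e_2}h$ satisfies $he^\Phi=\mu\cdot\nabla(e^\Phi-1)$. At infinity, $e^\Phi-1=(2\pi z)^{-1}\int_\Sigma h+O(|z|^{-2})$. The divergence theorem gives $\int_\Sigma he^\Phi=\int_\Sigma h$. By \eqref{in:trudinger}, this identity extends to $h\in L^2(\Sigma\cap B_1)$.

As $e^{\i\xi\cdot x}\chi^2$ is constant on these planes, \eqref{id:limit} becomes $\int e^{\i\xi\cdot x}\chi^2\mu\cdot Z=0$. When $K\to\infty$, $\chi$ tends to $1$ boundedly and almost everywhere. Hence
\[
(e_1+\i e_2)\cdot\int e^{\i\xi\cdot x}Z=0 .
\]
Here $(e_1,e_2)$ can be any orthonormal pair orthogonal to $\xi$. Changing the sign of $e_2$, we see that $\widehat Z(\xi)$ is parallel to $\xi$. Thus $\dd Z=0$, that is, $\dd b_1=\dd b_2$ and $\dd A_1=\dd A_2$. The field $b_1-b_2$ is curl free, divergence free and compactly supported, so it vanishes.

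Assume now that $q_1-q_2\in L^s$, where we may suppose $1<s\le2$. We have $A_1-A_2=\nabla\varphi$ for a real $\varphi\in H^1$ supported in $B_1$. Multiplication by $e^{-\i\varphi}$ preserves $H^1_{\rm loc}\cap L^\infty_{\rm loc}$, and $\nabla_{A_1}(e^{-\i\varphi}y)=e^{-\i\varphi}\nabla_{A_2}y$. So the hypothesis of the theorem also holds for the triples $(A_1,b_1,q_1)$ and $(A_1,b_1,q_2)$. For these, $Z=0$, $V=q_1-q_2$, and $a\tilde a=e^{\i\xi\cdot x}\chi^2$.

Take $\beta=1/s$. Choose $V^m\in C_c^\infty(B_1)$ with $\|V-V^m\|_{L^s}\le4^{-m}$, and enlarge $W$ so that $|V-V^m|\le2^{-m}W^{2\beta}$. Jensen's inequality gives $[W^{2\beta}]\le CW_\tau^{2\beta}$. Hence Proposition \ref{prop:cgo} implies
\[
\int|V-V^m||w\tilde w|\le C2^{-m}\|W_\tau^\beta\langle w\rangle\|\,\|W_\tau^\beta\langle\tilde w\rangle\|\le C2^{-m}.
\]
We can therefore let $\varepsilon\to0$ in the identity $\int Vw\tilde w=0$, and obtain $\int e^{\i\xi\cdot x}\chi^2V=0$. Letting $K\to\infty$ shows that $\widehat V=0$.\qed

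\section{Proof of Theorem \ref{th:counter}}\label{sec:counter}

After a translation and a dilation, we may assume that $\overline{B_1}\subset\Omega$.

\subsection{Magnetic potentials below $L^2$}
We use the classical Aharonov--Bohm potential with integer flux. Take a radial $\psi\in C_c^\infty(B_1;[0,1])$ with $\psi(0)=1$, having $1/2$ as a regular value. The function $z=1-2\psi+\i x_n\psi$ equals $1$ near $\partial\Omega$. It vanishes transversally on the codimension-two manifold $\Gamma=\{\psi=1/2,\ x_n=0\}$, and nowhere else.

Put $g=z/|z|$ and $A=\i\bar g\nabla g$. Then $A$ is real and $|A|\le C/\operatorname{dist}(x,\Gamma)$, so $g\in W^{1,r}(\Omega)$ and $A\in L^r$ for all $r<2$. The circulation of $A$ along a small loop around $\Gamma$ is $\pm2\pi$. Hence $A$ is not a gradient, and $\dd A\ne0$.

Since $\nabla_A(gu)=g\nabla u$, multiplication by $g$ maps $H^1\cap L^\infty$ bijectively onto the bounded functions $y$ with $\nabla_Ay\in L^2$. It carries the Dirichlet form to the magnetic form, and it is the identity near $\partial\Omega$. This proves (a).

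\subsection{Compressible fields in $L^2$}
The obstruction is a failure of unique continuation, a phenomenon established for drifts below $L^n$ by Koch and Tataru \cite{KT}. For $L^2$ drifts a packing of balls gives a short construction.

Let $\Psi\in C^{1,1}$ be the radial function supported in $\overline{B_1}$ with $\Delta\Psi=1_{B_1}-2^n1_{B_{1/2}}$. Cover $B_1$, up to a null set, by disjoint closed balls $D_i\subset B_1\setminus\partial B_{1/2}$, with centres $x_i$ and radii $r_i\le r_0$. On $D_i$, $\Delta\Psi$ is a constant $c_i\in\{1,1-2^n\}$. Let $D_i'$ be the concentric closed ball of radius $\delta_i=r_i^{n/(n-2)}$, and put $\lambda_i=(r_i/\delta_i)^n$.

Let $\psi_i$ be radial about $x_i$, supported in $D_i$, and such that $\Delta\psi_i=c_i(\lambda_i1_{D_i'}-1_{D_i})$. Then $|\nabla\psi_i|\le Cr_i^n\max(|x-x_i|,\delta_i)^{1-n}$. It follows that $|\psi_i|\le C$ and $\|\nabla\psi_i\|_{L^2}^2\le Cr_i^n$. Hence $\psi=\Psi+\sum_i\psi_i$ belongs to $H^1\cap L^\infty$, is supported in $\overline{B_1}$, and satisfies
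\[
\Delta\psi=\sum_ic_i\lambda_i1_{D_i'}\in L^1\setminus\{0\}.
\]

On $D_i'$ the Hessian of $\psi$ is $n^{-1}c_i(\lambda_i-1)\mathrm{Id}+O(1)$. If $r_0$ is small, then $|\nabla\psi(x)-\nabla\psi(y)|\ge c\lambda_i|x-y|$ there. So $2|\nabla\psi(x)|\ge c\lambda_i|x-y_i|$ on $D_i'$, where $y_i$ minimizes $|\nabla\psi|$ on that ball. Define $b_1=\Delta\psi\,\nabla\psi/|\nabla\psi|^2$ on $\bigcup_iD_i'$, and $b_1=0$ elsewhere. Then
\[
\int|b_1|^2\le C\sum_i\int_{D_i'}|x-y_i|^{-2}\,\dd x\le C\sum_i\delta_i^{n-2}=C\sum_ir_i^n<\infty .
\]

For small $\epsilon>0$, the function $h=1+\epsilon\psi\ge1/2$ solves $-\Delta h+b_1\cdot\nabla h=0$. Put $b_2=b_1-2\nabla h/h$, which belongs to $L^2$ and differs from $b_1$. In the weak sense,
\[
(-\Delta+b_1\cdot\nabla)(hu)=h(-\Delta+b_2\cdot\nabla)u\qquad\text{for }u\in H^1\cap L^\infty .
\]
Multiplication by $h$ is a bijection of $H^1\cap L^\infty$ and is the identity near $\partial\Omega$. The two Cauchy data sets therefore coincide, which proves (b).\qed

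\end{document}
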